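\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\allowdisplaybreaks

\begin{document}

\title[Anisotropic Alexandrov--Fenchel inequalities]{Alexandrov--Fenchel Inequalities For Star-Shaped $k$-Convex Hypersurfaces With Respect To An Arbitrary Wulff Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
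Let $W\subset\R^{n+1}$ be a smooth convex body of positive curvature. We prove the sharp Alexandrov--Fenchel inequalities between the mixed volumes of $W$ and any star-shaped domain which is $k$-convex with respect to $W$, for every $1\le k\le n-1$. Equality holds only for homothets of $W$. This was known when $W$ is a ball, by Guan and Li, and when $k=1$, by Xia. We also obtain a Brunn--Minkowski inequality for these non-convex domains. The proof compares the mixed volume with the number of monomials in the domain which are independent modulo $k$ generic Laurent polynomials. The comparison rests on a monotonicity property along expanding flows, which we apply to the flow whose speed is the support function. No curvature estimate for an inverse curvature flow is needed. As an application, we prove a Minkowski type inequality involving a third convex body.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
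\tableofcontents

\section{Introduction}

The Alexandrov--Fenchel inequalities compare the mixed volumes of convex bodies, see \cite{Sch}. Mixed volumes with a fixed smooth body are curvature integrals, so they make sense for non-convex domains, and it is natural to ask how far convexity can be weakened. Expanding flows give an answer when the fixed body is a ball. Gerhardt \cite{Ge} and Urbas \cite{Ur} proved that inverse curvature flows deform star-shaped hypersurfaces into spheres. Guan and Li \cite{GL} found monotone quantities along these flows and deduced the quermassintegral inequalities for all star-shaped $k$-convex domains.

This Euclidean result has been extended in several directions. Chang and Wang \cite{CW} obtained non-sharp inequalities by optimal transport. The Minkowski inequality holds for outward minimizing domains, see \cite{AFM}. Spiral-star-shaped and axisymmetric hypersurfaces are treated in \cite{Li,SW}, and surfaces and $(n-1)$-convex hypersurfaces in \cite{LL1,LL2}.

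Much less is known when the ball is replaced by a general Wulff shape $W$. Xia \cite{X1} formulated the inequalities for non-convex domains in this setting. He proved the case $k=1$ for star-shaped hypersurfaces by the inverse anisotropic mean curvature flow; see also Xia and Yin \cite{XY}. His regularity argument uses the quasilinear structure of the mean curvature, because the evolution equation of the largest principal curvature contains bad anisotropic terms. For $k\ge2$, the flows of Xia \cite{X2} and of Wei and Xiong \cite{WX} start from convex hypersurfaces. To our knowledge, the inequalities for star-shaped $k$-convex hypersurfaces and general $W$ have remained open for every $k\ge2$. We prove them in this paper.

Our condition on the Wulff shape is the usual one. It includes no symmetry and no closeness to a ball.

\begin{assumption}\label{a1}
$W\subset\R^{n+1}$, $n\ge2$, is a convex body with the origin in its interior. Its support function $\gamma$ is smooth on $\R^{n+1}\setminus\{0\}$, and $D^2\gamma(\nu)$ is positive definite on $\nu^\perp$ for every $\nu\ne0$.
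\end{assumption}

Let $\Omega$ be a compact domain with smooth boundary $M$ and outer unit normal $\nu$. We call $\Omega$ \emph{star-shaped} if, after a translation, its support function $u=\langle X,\nu\rangle$ is positive on $M$. The anisotropic normal is $\nu_W=D\gamma(\nu)$, and the anisotropic principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$ are the eigenvalues of $d\nu_W$. Let $\sigma_j$ be the $j$th elementary symmetric function, $E_j=\binom nj^{-1}\sigma_j$, and
\[
\Gamma_k=\{\kappa\in\R^n:\sigma_1(\kappa)>0,\dots,\sigma_k(\kappa)>0\}.
\]
The domain is \emph{$k$-convex} if $\kappa\in\overline\Gamma_k$ on $M$, and \emph{strictly $k$-convex} if $\kappa\in\Gamma_k$ on $M$. Put
\[
V_0(\Omega)=|\Omega|,\qquad V_j(\Omega)=\frac1{n+1}\int_ME_{j-1}(\kappa)\,\gamma(\nu)\,d\mu,\quad 1\le j\le n+1.
\]
For convex $\Omega$, this is the mixed volume of $n+1-j$ copies of $\Omega$ and $j$ copies of $W$.

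Our main result is the following.

\begin{theorem}\label{t1}
Let $W$ satisfy Assumption \ref{a1}, let $1\le k\le n-1$, and let $\Omega\subset\R^{n+1}$ be star-shaped and $k$-convex. Then
\begin{equation}\label{AF}
\left(\frac{V_{k+1}(\Omega)}{|W|}\right)^{\frac1{n-k}}\ge\left(\frac{V_l(\Omega)}{|W|}\right)^{\frac1{n+1-l}},\qquad 0\le l\le k.
\end{equation}
Equality holds if and only if $\Omega=X_0+rW$ for some $X_0\in\R^{n+1}$ and $r>0$.
\end{theorem}

If $W$ is a ball, this is the theorem of Guan and Li \cite{GL}. If $k=1$, it is the theorem of Xia \cite{X1}. We derive it from an inequality of Brunn--Minkowski type. A sum of non-convex domains need not be smooth, so the statement involves a domain containing the sum.

\begin{theorem}\label{t2}
Let $W$ and $k$ be as in Theorem \ref{t1}. Let $K$, $L$ and $\Omega$ be star-shaped $k$-convex domains with $K+L\subset\Omega$. Then
\begin{equation}\label{BM}
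V_k(\Omega)^{\frac1{n+1-k}}\ge V_k(K)^{\frac1{n+1-k}}+V_k(L)^{\frac1{n+1-k}}.
\end{equation}
\end{theorem}

We describe the method. Take a fine lattice and $k$ generic Laurent polynomials whose exponents lie in small multiples of $W$. To any bounded set we attach the number of its monomials which are linearly independent on the common zero set of these polynomials. This number satisfies a Brunn--Minkowski inequality for all sets. The main task is to show that, for a star-shaped strictly $k$-convex domain, it is asymptotically a multiple of $V_k$.

The key estimate says that, along an expanding flow of strictly $k$-convex hypersurfaces, a related dimension grows no faster than $V_k$. It is local. Near a given point, the condition $\kappa\in\Gamma_k$ allows us to replace $W$ by a zonotope along whose edges the hypersurface is convex and has $(k-1)$-convex projections. This gives an induction on $k$. The zonotope changes from point to point, but generic polynomials do at least as well as each special choice. We then follow the flow $\partial_tX=u\nu$ backward to a point and forward to a large domain.

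The algebraic approach to mixed volumes of convex bodies goes back to Teissier \cite{Te} and Khovanskii. The use of valuations together with the Brunn--Minkowski inequality is due to Okounkov \cite{Ok}, Kaveh and Khovanskii \cite{KK}, and Lazarsfeld and Musta\c t\u a \cite{LM}. Counting monomials modulo generic Laurent polynomials is the method of Kouchnirenko \cite{Ko}. Local approximation of smooth bodies by zonoids appears in Weil \cite{We}; we need a version with prescribed directions. Our contribution is the computation of the dimension for non-convex domains.

Section 2 collects notation and basic facts. Section 3 contains the local estimate, and Section 4 applies it along expanding flows. Theorems \ref{t1} and \ref{t2} are proved in Section 5. Some further inequalities are given in Section 6.

\section{Preliminary}

We write $d=n+1$ and $m=d-k$. For sets $S,P\subset\R^d$ let
\[
S\ominus P=\{X:X+P\subset S\}.
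\]

\subsection{Parallel hypersurfaces}
For small $|r|$, let $\Omega^{(r)}$ be the domain bounded by the hypersurface $X+r\nu_W$. It equals $\Omega+rW$ if $r\ge0$ and $\Omega\ominus|r|W$ if $r\le0$. Its normal is again $\nu$, its curvatures are $\kappa_i/(1+r\kappa_i)$, and its area element is $\prod_i(1+r\kappa_i)\,d\mu$. Hence
\begin{equation}\label{steiner}
|\Omega^{(r)}|=\sum_{j=0}^d\binom djV_j(\Omega)\,r^j.
\end{equation}
If $M$ moves with normal speed $\varphi$, so does the parallel hypersurface at the corresponding point. Differentiating \eqref{steiner} gives the variation formula of Reilly \cite{Re},
\begin{equation}\label{var}
\frac d{dt}V_j=\frac{d-j}{d}\int_ME_j\,\varphi\,d\mu .
\end{equation}
In particular $\frac d{dr}V_j(\Omega^{(r)})=(d-j)V_{j+1}(\Omega^{(r)})$.

\begin{lemma}\label{approx}
Every star-shaped $k$-convex domain is a smooth limit of star-shaped strictly $k$-convex domains.
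\end{lemma}

\begin{proof}
Assume $u>0$. Let $F$ be the Minkowski functional of $\Omega$, and put $\Omega_\theta=\{F^2+\theta|X|^2\le1\}$. For $X\in\partial\Omega_\theta$ let $\hat X=X/F(X)\in M$. We have $D^2(F^2/2)\ge FD^2F$, and $FD^2F$ is homogeneous of degree zero and annihilates $X$. So the second fundamental form of $\partial\Omega_\theta$ at $X$ is at least $P^*h+c\theta I$ with $c>0$. Here $h$ is the second fundamental form of $M$ at $\hat X$, and $P$ is the projection along $X$ between the two tangent spaces, multiplied by a factor $1+O(\theta)$.

The two normals differ by $O(\theta)$. Thus $P$ is an isometry up to $O(\theta)$ for the inner products $(D^2\gamma)^{-1}$. By the min-max principle, the ordered curvatures of $\partial\Omega_\theta$ are at least $\kappa_i-C\theta|\kappa_i|+c\theta$, for new constants $c,C>0$. Those of the inner parallel domain $\Omega_\theta^{(-A\theta)}$ are therefore at least
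\[
\kappa_i+\theta\,(c-C|\kappa_i|+A\kappa_i^2)-O(\theta^2).
\]
For $A=C^2/c$ and small $\theta$ this exceeds $\kappa_i$. The sum of a vector in $\overline\Gamma_k$ and a vector with positive entries lies in $\Gamma_k$, and the lemma follows.
\end{proof}

\subsection{Graphs}
Write points of $\R^d$ as $(x,y)\in\R^n\times\R$ and call the $y$-direction vertical. For a smooth function $f$ on $\R^n$ put
\[
S_f=\{y\le f(x)\},\qquad p=-Df,\qquad Q=-D^2f.
\]
Let $g(p)=\gamma(p,1)$ and $B=D^2g(p)$. The horizontal part of $\nu_W$ is $Dg(p)$, so the anisotropic principal curvatures of $\partial S_f$ are the eigenvalues of $BQ$.

Suppose that $f_0=f_1$ outside a compact set. Join them by a smooth path $f_t$ which is constant outside a compact set, and define
\[
I_k(f_0,f_1)=\int_0^1\!\!\int_{\R^n}\sigma_k(BQ)\,\partial_tf_t\,dx\,dt.
\]
For small $r$, the sum $\sum_kr^kI_k$ is the signed volume between the $r$-parallel graphs of $f_0$ and $f_1$. Hence $I_k$ does not depend on the path. If two domains $\Omega\subset\Omega'$ differ only in a region where they agree with $S_{f_0}$ and $S_{f_1}$, and these two subgraphs differ only there, then \eqref{steiner} gives
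\begin{equation}\label{IV}
I_k(f_0,f_1)=\binom dk\big(V_k(\Omega')-V_k(\Omega)\big).
\end{equation}

\subsection{Elementary symmetric functions}
Let $B$ be a positive definite form on covectors and $Q$ a symmetric form on vectors of $\R^n$. For $e\in\R^n$ put
\[
D_j(e)=\frac{\partial}{\partial\beta}\Big|_{\beta=0}\sigma_j\big((B+\beta\,e\otimes e)Q\big).
\]
Thus $D_1(e)=Q(e,e)$. If $e=(1,e')$, we use the coordinates $x=x_1e+(0,\xi)$ with $\xi\in\R^{n-1}$. Let $B^e$ be the restriction of $B$ to the covectors $(-e'\cdot q,q)$, $q\in\R^{n-1}$, which annihilate $e$. If $Q(e,e)\neq0$, let $Q^e$ be the Schur complement of the entry $Q(e,e)$ in these coordinates.

\begin{lemma}\label{good}
{\rm(i)} If $e=(1,e')$ and $Q(e,e)\ne0$, then $D_j(e)=Q(e,e)\,\sigma_{j-1}(B^eQ^e)$.

{\rm(ii)} If the eigenvalues of $BQ$ lie in $\Gamma_k$, then $B=\sum_ac_a\,e^a\otimes e^a$ for finitely many $c_a>0$ and $e^a\in\R^n$ with $D_j(e^a)>0$ for $1\le j\le k$.
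\end{lemma}

\begin{proof}
(i) We may assume that $e$ is the first coordinate vector and, by continuity, that $Q$ is invertible. The lower right block of $Q^{-1}$ is $(Q^e)^{-1}$, and $\det Q=Q(e,e)\det Q^e$. So the coefficient of $\beta$ in $\det Q\cdot\det(Q^{-1}+rB+r\beta\,e\otimes e)$ is $rQ(e,e)\det(I+rB^eQ^e)$. Now compare powers of $r$.

(ii) Choose a basis in which $B=I$ and $Q=\operatorname{diag}(\kappa)$. Then
\[
D_j(e)=\sum_i\kappa_i\frac{\partial\sigma_j}{\partial\kappa_i}\,e_i^2 .
\]
For every $e\in\{\pm1\}^n$ this equals $j\sigma_j(\kappa)>0$. The average of $e\otimes e$ over these vectors is $I$.
\end{proof}

\subsection{Laurent polynomials}
Let $\Lambda\subset\R^d$ be a lattice of covolume $\det\Lambda$, and let $\Lambda_N=N^{-1}\Lambda$. The group algebra $\C[\Lambda_N]$ is a ring of Laurent polynomials with monomials $z^X$, $X\in\Lambda_N$. For $E\subset\R^d$ put
\[
\cL(E)=\operatorname{span}\{z^X:X\in E\cap\Lambda_N\}.
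\]
Fix $\eps_1,\dots,\eps_k>0$ and $s=(s_1,\dots,s_k)$ with $s_i\in\cL(\eps_iW)$. For $S\subset S'$ with $S'\setminus S$ bounded, define
\[
\cM(S',S;s)=\cL(S')\Big/\Big(\cL(S)+\sum_{i=1}^ks_i\,\cL(S'\ominus\eps_iW)\Big).
\]
This is the cokernel of a matrix. Its rows are indexed by the lattice points $Y\in S'\setminus S$, and its columns by the pairs $(i,X)$ with $X$ a lattice point of $S'\ominus\eps_iW$. The entry is the coefficient of $z^{Y-X}$ in $s_i$. The following properties are immediate.

\begin{itemize}
\item[(a)] On any linear space of tuples $s$, the minimum of $\dim\cM(S',S;s)$ is attained on a dense Zariski open set.
\item[(b)] Adding or deleting one row or one column changes the dimension of the cokernel by at most one.
\item[(c)] If $S\subset S'\subset S''$, then $\dim\cM(S'',S;s)\le\dim\cM(S'',S';s)+\dim\cM(S',S;s)$.
\item[(d)] $\cM(S',S;s)$ depends only on the parts of $S$ and $S'$ within distance $\max_i\eps_i\operatorname{diam}W$ of $S'\setminus S$.
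\end{itemize}

For $0<\theta<1$, let $c_k^{N,\theta}(S',S)$ be the minimum of $\dim\cM(S',S;s)$ over all $s_i\in\cL((1-\theta)\eps_iW)$. It is nondecreasing in $\theta$. Put
\[
c_k(S',S)=\sup_\Lambda\ \lim_{\theta\to0}\ \limsup_{N\to\infty}\ \det\Lambda_N\cdot c_k^{N,\theta}(S',S).
\]
This number depends on $W$ and on $\eps_1,\dots,\eps_k$. It is unchanged if $S$, $S'$ and $W$ are rotated together, and by (a) and (c) it is subadditive along increasing chains of sets.

We need two algebraic facts. Let $\Delta$ be a $d$-dimensional polytope with vertices in $\Lambda_N$. Assume that it is normal, which means that the graded ring $R=\bigoplus_{\ell\ge0}R_\ell$, $R_\ell=\cL(\ell\Delta)$, is generated in degree one. Every lattice polytope has a normal multiple \cite{BG}. The function $H(\ell)=\dim R_\ell$ is the Ehrhart polynomial, with leading term $|\Delta|\,\ell^d/\det\Lambda_N$. Write $\nabla_aH(\ell)=H(\ell)-H(\ell-a)$.

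\begin{lemma}\label{alg}
Let $k\le d-2$, let $a_i\ge1$, and let $s_i\in R_{a_i}$, $1\le i\le k$, be generic. Then the following hold.

{\rm(i)} $\dim\big(R/(s_1,\dots,s_j)\big)_\ell=\nabla_{a_1}\cdots\nabla_{a_j}H(\ell)$ for $j\le k$ and $\ell\ge a_1+\dots+a_j$.

{\rm(ii)} The ring $\cO=\C[\Lambda_N]/(s_1,\dots,s_k)$ is an integral domain of dimension $m$. The kernel of $R_\ell\to\cO$ is $\sum_is_iR_{\ell-a_i}$.
\end{lemma}

\begin{proof}
Hochster's theorem \cite{Ho} states that a normal affine semigroup ring is Cohen--Macaulay, and it applies to $R$. Each $R_{a_i}$ is a very ample linear system on the toric variety $\operatorname{Proj}R$. By Bertini's theorem \cite{Jo}, a generic member of a very ample system on a complex projective variety of dimension at least two is reduced and irreducible. So $s_1,\dots,s_k$ cut out an integral subscheme of dimension $m$, and for generic $s$ it meets the torus. The $s_i$ then form a regular sequence, which gives (i).

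The ring $R/(s_1,\dots,s_k)$ is Cohen--Macaulay, so it has no embedded primes. It is therefore an integral domain. All monomials are nonzero in it, so it injects into its localization at the monomials. The degree zero part of this localization is $\cO$, which gives (ii).
\end{proof}

Let $\Lambda=\Z^d$. For a bounded set $E$, let $\rk(E)$ be the dimension of the image of $\cL(E)$ in $\cO$. It is monotone in $E$ and invariant under translations by $\Lambda_N$. The next lemma is the valuation argument of \cite{Ok,KK,LM}, with the device of adding a discrete cube as in \cite{GT}.

\begin{lemma}\label{rankBM}
If $\rk(E),\rk(F)>0$, then
\[
\rk\big(E+F+[0,1/N]^d\big)^{1/m}\ge\rk(E)^{1/m}+\rk(F)^{1/m}.
\]
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_d$ be the monomials of the standard basis of $\Lambda_N$. Choose a smooth point $z^0$ of $\operatorname{Spec}\cO$. Some $m$ of the functions $z_i-z_i^0$ are local coordinates there; call them $t_1,\dots,t_m$. Since $\cO$ is a domain, it embeds in $\C[[t_1,\dots,t_m]]$.

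Assign to a nonzero power series its lexicographically smallest exponent. This exponent is additive under products, and on a finite dimensional subspace it takes as many values as the dimension. Let $A_E,A_F\subset\Z^m$ be the sets of values on the images of $\cL(E)$ and $\cL(F)$. The square-free products of the $t_i$ lie in $\cL([0,1/N]^d)$. Hence
\[
\rk\big(E+F+[0,1/N]^d\big)\ge\#\big(A_E+A_F+\{0,1\}^m\big).
\]
The right side is the volume of $(A_E+[0,1]^m)+(A_F+[0,1]^m)$. Now apply the Brunn--Minkowski inequality for compact sets in $\R^m$.
\end{proof}

\section{A Priori Estimates}

In this section we estimate $c_k$ for a small bump on a strictly $k$-convex graph. The induction replaces $W$ by its projections. We therefore fix a body $W^\sharp\subset\R^D$ which satisfies Assumption \ref{a1} and has real analytic support function, and we consider the bodies
\[
W=TW^\sharp,\qquad T:\R^D\to\R^{d}\ \text{linear and surjective}.
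\]
They have the same properties. Bounds on their curvature and on the Taylor coefficients of $g$ are uniform for $T$ near a given map $T_0$. We write $B_0=D^2g(0)$ for $T=T_0$.

Suppose that $B_0=\sum_ac_a\,e^a\otimes e^a$, where the sum is finite, $c_a>0$, and each $e^a$ has first coordinate $1$. For $\eta>0$ let
\[
\cV_\eta=\big\{v=(e,-\tau)\in\R^n\times\R:\ e_1=1,\ \min_a|e-e^a|\le\eta,\ |\tau|\le\eta\big\}.
\]
We first show that, near its top point, $W$ agrees with a zonoid generated by these directions.

\begin{lemma}\label{zonoid}
Given $\eta>0$, there are $\delta,r_0,t_0,C>0$ with the following property. For $|T-T_0|\le\delta$ there are countably many vectors $e_b$ and smooth functions $\psi_b\ge0$ on $[-t_0,t_0]$ such that $\sum_b\sup\psi_b\le C$, $(e_b,-\tau)\in\cV_\eta$ for $|\tau|\le t_0$, and the following hold.

{\rm(i)} For $|p|\le r_0$ we have $|e_b\cdot p|\le t_0$ and
\[
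D^2g(p)=\sum_b\psi_b(e_b\cdot p)\,e_b\otimes e_b.
\]

{\rm(ii)} Define a measure $\omega$ on $\cV_\eta$ by $\int\Phi\,d\omega=\sum_b\int_{-t_0}^{t_0}\Phi(e_b,-\tau)\psi_b(\tau)\,d\tau$. Then the zonoid
\[
Z=D\gamma(0,1)+\int[0,\operatorname{sgn}(\tau)v]\,d\omega(v)
\]
is contained in $W$, and $D\gamma(p,1)\in Z$ for $|p|\le r_0$.
\end{lemma}

\begin{proof}
Let $\eta'$ be a small multiple of $\eta$, and let $e^*$ be one of the $e^a$. For a multi-index $\alpha$ with $|\alpha|=j\ge3$ and for $h=\eta'/j$, taking finite differences of $e\mapsto(e\cdot p)^j$ gives
\[
p^\alpha=\frac1{j!\,h^j}\sum_{\beta\le\alpha}(-1)^{|\alpha-\beta|}\binom\alpha\beta\big((e^*+h\beta)\cdot p\big)^j .
\]
Here $|h\beta|\le\eta'$, and the absolute values of the coefficients add up to at most $(6/\eta')^j$. Since $g$ is analytic, its Taylor series beyond degree two can be written as
\[
\sum_b\lambda_b(e_b\cdot p)^{j_b},\qquad |e_b-e^*|\le\eta',\qquad\sum_{b:\,j_b=j}|\lambda_b|\le C_1^j .
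\]

Let $t_1>0$ be small. The function
\[
\phi_b(t)=\lambda_bt^{j_b}+\tfrac12|\lambda_b|\,j_b^2\,t_1^{j_b-2}\,t^2
\]
is convex on $[-t_1,t_1]$. The quadratic terms that we have added sum to a form of size $O(t_1)$. Subtracting this form from $D^2g(0)$ leaves a matrix $B_1$ close to $B_0$. With $A=B_1^{1/2}B_0^{-1/2}$ we have $B_1=\sum_ac_a(Ae^a)\otimes(Ae^a)$, and $|Ae^a-e^a|\le\eta'$ if $t_1$ and $\delta$ are small.

We add the vectors $Ae^a$ and the functions $c_at^2/2$ to our list, rescale every $e_b$ to have first coordinate $1$, and decrease $t_1$. For some $r_1>0$ we obtain
\[
g(p)=g(0)+Dg(0)\cdot p+\sum_b\phi_b(e_b\cdot p),\qquad |p|\le r_1,
\]
where $|e_b|\,r_1\le t_1$, each $\phi_b$ is convex on $[-t_1,t_1]$, $\phi_b(0)=\phi_b'(0)=0$, and $\sum_b\sup\phi_b''\le C$. Put $\psi_b=\phi_b''$. Let $t_0\le\min(\eta,t_1)$ be small, and choose $r_0<r_1$ with $2r_0\sup_b|e_b|\le t_0$. Then (i) holds.

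At $(p,1)$, the support function of $[0,\operatorname{sgn}(\tau)v]$ is $(e\cdot p-\tau)_+$ if $\tau>0$ and $(\tau-e\cdot p)_+$ if $\tau<0$. By Taylor's formula, the support function $h_Z$ of $Z$ satisfies $h_Z(p,1)\le g(p)$ for $|p|\le r_1$, with equality on a neighbourhood of $\{|p|\le r_0\}$. Hence $D\gamma(p,1)=Dh_Z(p,1)\in Z$ for $|p|\le r_0$.

If a unit vector $\nu$ is not a positive multiple of some $(p,1)$ with $|p|\le r_1$, then strict convexity gives $\gamma(\nu)-\langle D\gamma(0,1),\nu\rangle\ge c(r_1)>0$. The set $Z$ lies within distance $Ct_0$ of $D\gamma(0,1)$. For small $t_0$ we conclude that $h_Z\le\gamma$ everywhere, that is, $Z\subset W$.
\end{proof}

We can now prove the main estimate. Its error term is
\[
\mathcal E(\eps_1,\dots,\eps_k)=\sum_{i=1}^k\eps_1\cdots\eps_{i-1}\,\eps_i^2 .
\]

\begin{proposition}\label{local}
Let $0\le k<n$. Let $T_0$ be given, and let $Q_0$ be a symmetric matrix such that the eigenvalues of $B_0Q_0$ lie in $\Gamma_k$. There are $\delta,C>0$ with the following property. Suppose that $|T-T_0|\le\delta$, and that $f_0\le f_1$ are smooth functions on $\R^n$ such that, for some $x_0$ and for $i=0,1$,
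\begin{equation}\label{hyp}
|D^2f_i+Q_0|\le\delta\ \text{ on }\R^n,\qquad|Df_i(x_0)|\le\delta,\qquad f_0=f_1\ \text{ for }|x-x_0|\ge\delta .
\end{equation}
Then for all $\eps_1,\dots,\eps_k\in(0,\delta]$,
\begin{equation}\label{main}
c_k(S_{f_1},S_{f_0})\le k!\,\eps_1\cdots\eps_k\,I_k(f_0,f_1)+C\,\mathcal E(\eps_1,\dots,\eps_k).
\end{equation}
\end{proposition}

\begin{proof}
For $k=0$ both sides equal the volume of $S_{f_1}\setminus S_{f_0}$. Let $k\ge1$, and assume the statement for $k-1$ in one dimension less. Write $S=S_{f_0}$ and $S'=S_{f_1}$. Constants $C$ depend only on $W^\sharp$, $T_0$ and $Q_0$. A set is called \emph{bounded} here if it lies within such a distance $C$ of $(x_0,f_0(x_0))$, or of the projection of this point.

\medskip
\emph{Step 1. The projected bumps.} Write $B_0=\sum_ac_a\,e^a\otimes e^a$ as in Lemma \ref{good}(ii). After a rotation of $\R^n$ and a rescaling of the $e^a$, each $e^a$ has first coordinate $1$. For $v=(e,-\tau)\in\cV_\eta$ with $e=(1,e')$, let
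\[
\pi_v(x_1,x',y)=(x'-x_1e',\ y+\tau x_1).
\]
This projection has kernel $\R v$ and preserves the vertical direction.

Let $f_t=(1-t)f_0+tf_1$. If $\eta$ and $\delta$ are small, then $-D^2f_t(e,e)\ge c>0$ on $\R^n$. Hence every line parallel to $v$ meets $S_{f_t}$ in a bounded interval, possibly empty. Moreover $\pi_vS_{f_t}=S_{f_t^v}$, where
\[
f_t^v(\xi)=\max_{x_1}\big\{f_t(x_1e+(0,\xi))+\tau x_1\big\}.
\]
The maximum is attained at the unique point of the line where $e\cdot p=\tau$. At this point, with $q=-Df_t^v$,
\[
p=(\tau-e'\cdot q,\,q),\qquad-D^2f_t^v=Q^e,\qquad\partial_tf_t^v=\partial_tf_t .
\]
The function $g$ of the body $\pi_vW$ is $q\mapsto g(\tau-e'\cdot q,q)$, and its Hessian is $B^e$.

By Lemma \ref{good}, the eigenvalues of $B_0^{e^a}Q_0^{e^a}$ lie in $\Gamma_{k-1}$. We apply the induction hypothesis to the finitely many pairs $(\pi_{(e^a,0)}T_0,\,Q_0^{e^a})$. We choose first $\eta$ and then $\delta$ so small that it applies to $\pi_vT$, $f_0^v$, $f_1^v$ for every $v\in\cV_\eta$. Let $c^v$ denote $c_{k-1}(\pi_vS',\pi_vS)$, formed with the body $\pi_vW$ and the parameters $\eps_2,\dots,\eps_k$. Let $I^v=I_{k-1}(f_0^v,f_1^v)$, which is continuous in $v$. Then
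\begin{equation}\label{ind}
c^v\le(k-1)!\,\eps_2\cdots\eps_k\,I^v+C\,\mathcal E(\eps_2,\dots,\eps_k).
\end{equation}

Take $r_0$, $\omega$ and $Z$ from Lemma \ref{zonoid}. We decrease $\delta$ so that $|Df_t|\le r_0$ for $|x-x_0|\le(1+2\operatorname{diam}W)\delta$. For each $b$, the map $x\mapsto(e_b\cdot p,\xi)$ is a diffeomorphism of $\R^n$ with Jacobian $Q(e_b,e_b)$. We compute $I^v$ along the path $f_t^v$ and use Lemma \ref{good}(i) and Lemma \ref{zonoid}(i):
\begin{align}
\int I^v\,d\omega(v)&=\int_0^1\!\!\int_{\R^n}\sum_b\psi_b(e_b\cdot p)\,Q(e_b,e_b)\,\sigma_{k-1}(B^{e_b}Q^{e_b})\,\partial_tf_t\,dx\,dt\notag\\
&=\int_0^1\!\!\int_{\R^n}\frac{\partial}{\partial\beta}\Big|_{\beta=0}\sigma_k\big((B+\beta B)Q\big)\,\partial_tf_t\,dx\,dt=k\,I_k(f_0,f_1).\label{crofton}
\end{align}

\medskip
\emph{Step 2. Projection commutes with $\ominus$.} We claim that, for $\pi=\pi_v$ and $0<\eps\le\delta$,
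\begin{equation}\label{commute}
\pi(S'\ominus\eps W)=\pi S'\ominus\eps\pi W.
\end{equation}
The inclusion $\subset$ is clear. By \eqref{hyp}, at each boundary point $S'$ contains a tangent paraboloid, and hence a tangent ball of a fixed radius. By Blaschke's rolling theorem \cite{Sch}, for small $\delta$ it contains the translate of $\eps W$ which is tangent at that point.

Let $\bar X$ belong to the right side of \eqref{commute}. Both sides are subgraphs, so we may raise $\bar X$ vertically until $\bar X+\eps\pi W$ touches $\partial(\pi S')$. The touching point is $\pi Y$, where $Y\in\partial S'$ has normal $\nu$ orthogonal to $v$. Put $X=Y-\eps D\gamma(\nu)$. Then $X+\eps W\subset S'$. Also $\pi X=\bar X$, since $\pi D\gamma(\nu)$ is the only point of $\pi W$ with the corresponding normal. This proves \eqref{commute}. The argument also shows that boundary points of $\pi(S'\ominus\eps W)$ in a bounded set have lifts $X$ in a bounded set.

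\medskip
\emph{Step 3. A special choice of $s_1$.} Fix a lattice $\Lambda$ and a small $\zeta>0$. We approximate $\omega$ by a finitely supported measure, and then shrink the resulting zonotope slightly towards the origin. This gives
\[
Z'=w+\sum_\alpha\lambda_\alpha[0,\pm v_\alpha]\subset\operatorname{int}W
\]
within Hausdorff distance $\zeta$ of $Z$, where each $v_\alpha\in\cV_\eta$ is parallel to a lattice vector. By \eqref{crofton} we can arrange that
\begin{equation}\label{riemann}
\sum_\alpha\lambda_\alpha\le C,\qquad\sum_\alpha\lambda_\alpha I^{v_\alpha}\le k\,I_k(f_0,f_1)+\zeta .
\end{equation}
Choose $\theta$ so small that $Z'\subset\operatorname{int}(1-\theta)W$ and that, for every $\alpha$ and $\pi=\pi_{v_\alpha}$,
\begin{equation}\label{theta}
\limsup_{N\to\infty}\ \det(\pi\Lambda_N)\;c_{k-1}^{N,2\theta}(\pi S',\pi S)\le c^{v_\alpha}+\zeta .
\end{equation}
From now on $N$ is large, and $o(1)$ refers to $N\to\infty$.

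Let $\pm\ell_\alpha v_\alpha$, $\ell_\alpha>0$, be the primitive vector of $\Lambda_N$ in the direction $\pm v_\alpha$. Then $\det(\pi_{v_\alpha}\Lambda_N)=\det\Lambda_N/\ell_\alpha$. Form a list $u_1,\dots,u_J$ in which this vector is repeated $\lfloor\eps_1\lambda_\alpha/\ell_\alpha\rfloor$ times, for each $\alpha$. Put
\[
Z_j=\sum_{i\le j}[0,u_i],\qquad\beta_j=\prod_{i\le j}(z^{u_i}-1),\qquad 0\le j\le J.
\]
Each $Z_j$ contains $0$ and has diameter at most $C\eps_1$. Choose $w_N\in\Lambda_N$ with $w_N\to\eps_1w$. Then $Z^*=w_N+Z_J$ converges to $\eps_1Z'$, so
\[
s_1=z^{w_N}\beta_J\in\cL((1-\theta)\eps_1W).
\]

For $\pi=\pi_{v_\alpha}$, the image of $(1-\theta)\eps_iW\cap\Lambda_N$ under $\pi$ contains $(1-2\theta)\eps_i\pi W\cap\pi\Lambda_N$. Denote by $\pi$ also the ring homomorphism $z^X\mapsto z^{\pi X}$. By property (a), we can choose $s_i\in\cL((1-\theta)\eps_iW)$, $i\ge2$, such that for all $\alpha$ at once
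\begin{equation}\label{choice}
\dim\cM(\pi S',\pi S;\pi s_2,\dots,\pi s_k)\le c_{k-1}^{N,2\theta}(\pi S',\pi S).
\end{equation}

\medskip
\emph{Step 4. A filtration.} Put
\[
\cN=\cL(S)+\sum_{i=1}^ks_i\cL(S'\ominus\eps_iW),\qquad F_j=\beta_j\,\cL(S'\ominus Z_j).
\]
Then $\cL(S')=F_0\supset F_1\supset\dots\supset F_J$, and
\begin{equation}\label{filt}
\dim\cM(S',S;s)=\sum_{j=1}^J\dim\frac{F_{j-1}+\cN}{F_j+\cN}+\dim\frac{F_J+\cN}{\cN}.
\end{equation}

We begin with the last term. The space $F_J$ is spanned by the polynomials $s_1z^X$ with $X+Z^*\subset S'$. Such a polynomial lies in $\cN$ if $X+\eps_1W\subset S'$, or if $X+Z^*$ misses $S'\setminus S$. For any other $X$, lower $X+\eps_1W$ vertically by the smallest amount $h>0$ which puts it inside $S'$. It then touches $\partial S'$ at a point where $|p|\le r_0$, and the point $X+\eps_1D\gamma(p,1)$ lies at height $h$ above the touching point. By Lemma \ref{zonoid}(ii), $X+\eps_1D\gamma(p,1)$ is within distance $2\zeta$ of $X+Z^*\subset S'$. Hence $h\le C\zeta$. So these $X$ lie in a bounded layer of thickness $C\zeta$ above the Lipschitz graph $\partial(S'\ominus\eps_1W)$. Therefore
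\begin{equation}\label{top}
\det\Lambda_N\cdot\dim\frac{F_J+\cN}{\cN}\le C\zeta+o(1).
\end{equation}

Next fix $j$. Let $u_j$ be parallel to $v_\alpha$, and write
\[
\pi=\pi_{v_\alpha},\qquad A'=S'\ominus Z_{j-1},\qquad A=S\ominus Z_{j-1}.
\]
Multiplication by $\beta_{j-1}$ maps $\cL(A')$ onto $F_{j-1}$, and it maps $(z^{u_j}-1)\cL(A'\ominus[0,u_j])$ onto $F_j$. It maps $\cL(A)$ and $s_i\cL(A'\ominus\eps_iW)$ into $\cN$. So the $j$th quotient in \eqref{filt} is a quotient of
\begin{equation}\label{piece}
\cL(A')\Big/\Big((z^{u_j}-1)\cL(A'\ominus[0,u_j])+\cL(A)+\sum_{i\ge2}s_i\cL(A'\ominus\eps_iW)\Big).
\end{equation}

The set $A'$ is an intersection of translates of $S'$, so each line parallel to $u_j$ meets it in an interval. The first relation in \eqref{piece} therefore identifies all monomials of $A'$ on such a line. It follows that \eqref{piece} is the cokernel of the matrix of multiplication by $\pi s_2,\dots,\pi s_k$, with rows indexed by $\pi(A'\cap\Lambda_N)\setminus\pi(A\cap\Lambda_N)$ and columns indexed by the sets $\pi((A'\ominus\eps_iW)\cap\Lambda_N)$.

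We compare this matrix with the one defining $\cM(\pi S',\pi S;\pi s_2,\dots,\pi s_k)$. For both, the rows and the nonzero columns are indexed by points of a bounded set. Let $E$ be one of the sets $S$, $S'$, $S'\ominus\eps_iW$. Clearly
\[
\pi\big((E\ominus Z_{j-1})\cap\Lambda_N\big)\subset\pi E\cap\pi\Lambda_N .
\]
Conversely, take a point of $\pi\Lambda_N$ in the bounded set which lies at least $C_2\eps_1$ below $\partial(\pi E)$. By Steps 1 and 2, it has a lift in a bounded set which lies at least $C_2\eps_1$ below $\partial E$. There $\partial E$ is a uniformly Lipschitz graph. For a suitable constant $C_2$, the lattice point of the same fibre nearest to this lift thus belongs to $E\ominus Z_{j-1}$.

Together with \eqref{commute}, this shows that the two matrices differ only by rows and columns indexed by $k+1$ bounded layers of thickness $C_2\eps_1$. By property (b), \eqref{theta} and \eqref{choice},
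\begin{equation}\label{mid}
\det\Lambda_N\cdot\dim\frac{F_{j-1}+\cN}{F_j+\cN}\le\ell_\alpha\big(c^{v_\alpha}+\zeta+C\eps_1+o(1)\big),
\end{equation}
uniformly in $j$.

\medskip
\emph{Step 5. Conclusion.} At most $\eps_1\lambda_\alpha/\ell_\alpha$ indices $j$ belong to a given $\alpha$. Inserting \eqref{top} and \eqref{mid} in \eqref{filt}, we get
\[
\limsup_{N\to\infty}\ \det\Lambda_N\cdot c_k^{N,\theta}(S',S)\le\eps_1\sum_\alpha\lambda_\alpha c^{v_\alpha}+C\eps_1^2+C\zeta .
\]
We use \eqref{ind} and \eqref{riemann}, and let $\zeta\to0$. Since
\[
\eps_1^2+\eps_1\,\mathcal E(\eps_2,\dots,\eps_k)=\mathcal E(\eps_1,\dots,\eps_k)
\]
and the constants do not depend on $\Lambda$, this proves \eqref{main}.
\end{proof}

\section{Monotonicity Along Expanding Flows}

In this section $\gamma$ is real analytic and $1\le k\le n-1$. We put
\[
U_j(\Omega)=\frac{d!}{(d-j)!}\,V_j(\Omega).
\]

\begin{proposition}\label{flow}
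Let $0\le j\le k$. Let $\Omega_t$, $t\in[a,b]$, be a smooth family of strictly $k$-convex domains with $u>0$, whose boundaries move by $\partial_tX=\varphi\nu$ with $\varphi\ge0$. There is a constant $C$ such that, for all sufficiently small $\eps_1,\dots,\eps_j$,
\[
c_j(\Omega_b,\Omega_a)\le\eps_1\cdots\eps_j\big(U_j(\Omega_b)-U_j(\Omega_a)\big)+C\,\mathcal E(\eps_1,\dots,\eps_j).
\]
\end{proposition}

\begin{proof}
Fix $t$ and a point of $\partial\Omega_t$. After a rotation, $\Omega_t$ is locally the subgraph of a function $f$ with $Df(x_0)=0$. Let $Q_0=-D^2f(x_0)$, and take $\delta$ from Proposition \ref{local}, with $j$ in place of $k$.

Let $f^*$ be the second order Taylor polynomial of $f$ at $x_0$. Let $\chi$ be a standard cutoff function which equals $1$ for $|x-x_0|\le r$ and vanishes for $|x-x_0|\ge2r$. For small $r<\delta$, the Hessian of $f^*+\chi(f-f^*)$ is within $\delta/2$ of $-Q_0$ on $\R^n$. If $\tilde f$ is sufficiently $C^2$-close to $f$, then $f^*+\chi(\tilde f-f^*)$ satisfies the first two conditions in \eqref{hyp}.

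Now let $\Omega'\subset\Omega''$ be two domains which are sufficiently $C^2$-close to $\Omega_t$ and differ only in a sufficiently small neighbourhood of the chosen point. Proposition \ref{local}, property (d) and \eqref{IV} give, for small $\eps_i$,
\begin{equation}\label{bump}
c_j(\Omega'',\Omega')\le\eps_1\cdots\eps_j\big(U_j(\Omega'')-U_j(\Omega')\big)+C\,\mathcal E(\eps_1,\dots,\eps_j).
\end{equation}

Let $\varrho_t$ be the radial function of $\Omega_t$. By compactness, we can choose a fine partition of unity $\chi_1,\dots,\chi_L$ on $\mathbb S^n$, and then a fine subdivision $a=t_0<\dots<t_I=b$, such that \eqref{bump} holds for any two consecutive domains in the increasing chain with radial functions
\[
\varrho_{t_i}+(\chi_1+\dots+\chi_l)(\varrho_{t_{i+1}}-\varrho_{t_i}),\qquad0\le i<I,\quad0\le l\le L.
\]
Adding these finitely many inequalities proves the proposition.
\end{proof}

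We now specify the polynomials. Let $\Lambda=\Z^d$. Given $\theta\in(0,1)$, choose a rational polytope $P$ with $(1-\theta/2)W\subset P\subset W$, and an integer $q$ such that $qP$ is a normal lattice polytope. We use Lemma \ref{alg} with
\[
\Delta=\frac qNP,\qquad a_i=\Big\lfloor\frac{\eps_iN}q\Big\rfloor .
\]
For large $N$ we have $(1-\theta)\eps_iW\subset a_i\Delta\subset\eps_iW$. Let $C_j(S',S)$ be the minimum of $\dim\cM(S',S;s_1,\dots,s_j)$ over $s_i\in R_{a_i}$, and let $C_j(S')=C_j(S',\emptyset)$. Then $C_j\le c_j^{N,\theta}$. Each argument below involves finitely many sets. We always choose $s$ so that it satisfies Lemma \ref{alg} and realizes the minima for all of them, which is possible by property (a).

For a quantity $G$ depending on $N,\theta,\eps_1,\dots,\eps_j$, put
\[
[G]_j^+=\limsup_{\eps_j\to0}\cdots\limsup_{\eps_1\to0}\ \limsup_{\theta\to0}\ \limsup_{N\to\infty}\ \frac{G}{N^d\eps_1\cdots\eps_j}.
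\]
Define $[G]_j^-$ in the same way with lower limits, and write $[G]_j$ when the two agree. In this order of limits, $\mathcal E(\eps_1,\dots,\eps_j)/(\eps_1\cdots\eps_j)$ tends to zero.

Let $\Omega$ be strictly $k$-convex with $u>0$. The solution of $\partial_tX=u\nu$ starting from $\partial\Omega$ consists of the boundaries of $e^t\Omega$, $t\in\R$, and all these domains are strictly $k$-convex. Proposition \ref{flow} gives
\begin{equation}\label{shell}
[C_j(b\Omega,a\Omega)]_j^+\le(b^{d-j}-a^{d-j})\,U_j(\Omega),\qquad0<a<b,\quad 0\le j\le k.
\end{equation}
We first run this flow backward.

\begin{lemma}\label{coker}
If $\Omega$ is strictly $k$-convex with $u>0$, then $[C_j(\Omega)]_j=U_j(\Omega)$ for $0\le j\le k$.
\end{lemma}

\begin{proof}
Choose $A$ with $\Omega\subset\frac A2W$, so that $\Omega\subset AP$ for every $\theta$. Let $t>0$ be small and let $\ell=\lceil AtN/q\rceil$. Then $t\Omega\subset\ell\Delta$, and $\ell\Delta+\eps_iW\subset\Omega$ for small $\eps_i$. So the image of $\cL(t\Omega)$ in $\cM(\Omega,\emptyset;s_1,\dots,s_j)$ is contained in a quotient of $(R/(s_1,\dots,s_j))_\ell$. By Lemma \ref{alg}(i),
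\[
C_j(\Omega)\le C_j(\Omega,t\Omega)+N^d\big(Ct^{d-j}\eps_1\cdots\eps_j+o(1)\big),
\]
where $C$ is independent of $t$. We apply \eqref{shell} and let $t\to0$. This gives $[C_j(\Omega)]_j^+\le U_j(\Omega)$.

The lower bound is proved by induction on $j$, for all such domains at once. For $j=0$ it is the count of lattice points. For $j\ge1$, multiplication by $s_j$ induces a linear map
\[
\cM(\Omega\ominus\eps_jW,\emptyset;s_1,\dots,s_{j-1})\longrightarrow\cM(\Omega,\emptyset;s_1,\dots,s_{j-1})
\]
whose cokernel is $\cM(\Omega,\emptyset;s_1,\dots,s_j)$. Hence
\[
C_j(\Omega)\ge C_{j-1}(\Omega)-C_{j-1}(\Omega^{(-\eps_j)}).
\]
For small fixed $\eps_j$, the domain $\Omega^{(-\eps_j)}$ is strictly $k$-convex with $u>0$. By the induction hypothesis and \eqref{var},
\[
[C_j(\Omega)]_j^-\ge\lim_{\eps_j\to0}\frac{U_{j-1}(\Omega)-U_{j-1}(\Omega^{(-\eps_j)})}{\eps_j}=U_j(\Omega).\qedhere
\]
\end{proof}

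Running the flow forward shows that the relations in $\cM$ account for almost all relations among the monomials of $\Omega$.

\begin{theorem}\label{rank}
If $\Omega$ is strictly $k$-convex with $u>0$, then $[\rk(\Omega)]_k=U_k(\Omega)$.
\end{theorem}

\begin{proof}
The relations defining $\cM(\Omega,\emptyset;s)$ vanish in $\cO$. So $\rk(\Omega)\le C_k(\Omega)$, and the upper bound follows from Lemma \ref{coker}.

Take $A$ as in the previous proof, and $b>1$ with $(A+2)W\subset b\Omega$. Let $\ell=\lceil AN/q\rceil$, so that $\cL(\Omega)\subset R_\ell$. If an element of $\cL(\Omega)$ vanishes in $\cO$, then by Lemma \ref{alg}(ii) it lies in
\[
\sum_is_iR_{\ell-a_i}\subset\sum_is_i\,\cL(b\Omega\ominus\eps_iW).
\]
Thus $\rk(\Omega)$ is at least the dimension of the image of $\cL(\Omega)$ in $\cM(b\Omega,\emptyset;s)$. This dimension equals $C_k(b\Omega)-C_k(b\Omega,\Omega)$. By Lemma \ref{coker} and \eqref{shell},
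\[
[\rk(\Omega)]_k^-\ge b^mU_k(\Omega)-(b^m-1)U_k(\Omega)=U_k(\Omega).\qedhere
\]
\end{proof}

\section{Proof Of Theorems \ref{t1} and \ref{t2}}

\begin{proof}[Proof of Theorem \ref{t2}]
Dilate $\Omega$ slightly about a point with respect to which it is star-shaped. This reduces the proof to the case $K+L\subset\operatorname{int}\Omega$. By Lemma \ref{approx} we may assume that the three domains are strictly $k$-convex. This condition is open under $C^2$-small changes of $\gamma$ on $\mathbb S^n$, and $V_k$ is continuous under such changes. Truncating the expansion of $\gamma$ in spherical harmonics, we may therefore assume that $\gamma$ is real analytic.

After translating the three domains, we have $u>0$ on each of them and $K+L\subset X_0+\operatorname{int}\Omega$ for some $X_0\in\R^d$. For large $N$ there is $X_N\in\Lambda_N$ with
\[
K+L+[0,1/N]^d\subset X_N+\Omega .
\]
Lemma \ref{rankBM} gives $\rk(\Omega)^{1/m}\ge\rk(K)^{1/m}+\rk(L)^{1/m}$. We divide by $(N^d\eps_1\cdots\eps_k)^{1/m}$ and apply Theorem \ref{rank} to the three domains. This proves \eqref{BM}.
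\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
At a point of $M$ farthest from the origin, all $\kappa_i$ are positive. Hence $V_j(\Omega)>0$ for $j\le k+1$.

Assume first that $\Omega$ is strictly $k$-convex. Let $L$ be any body satisfying Assumption \ref{a1}, with support function $h_L$. It is star-shaped and strictly $k$-convex with respect to $W$. For small $t>0$, the domain $\Omega+tL$ is bounded by $X+tDh_L(\nu)$, so it is also star-shaped and strictly $k$-convex. By Theorem \ref{t2},
\[
V_k(\Omega+tL)^{1/m}\ge V_k(\Omega)^{1/m}+tV_k(L)^{1/m}.
\]
Differentiating at $t=0$ by \eqref{var}, we obtain
\begin{equation}\label{mink}
\frac1d\int_ME_k\,h_L(\nu)\,d\mu\ge V_k(\Omega)^{\frac{m-1}m}\,V_k(L)^{\frac1m}.
\end{equation}
By Lemma \ref{approx}, this holds for all star-shaped $k$-convex domains.

For $L=W$, inequality \eqref{mink} is \eqref{AF} with $l=k$. A $k$-convex domain is $j$-convex for $1\le j\le k$, so the same inequality holds with $j$ in place of $k$. For $j=0$ it is the Wulff inequality $V_1^{n+1}\ge V_0^n|W|$. Chaining these inequalities proves \eqref{AF} for all $l$.

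Homothets of $W$ clearly give equality. Conversely, suppose that equality holds for some $l$. Then it holds for $l=k$. Let $M_+\subset M$ be the nonempty open set where $\kappa\in\Gamma_k$. Small variations supported in $M_+$ preserve star-shapedness and $k$-convexity. So the first variation of
\[
\frac1{m-1}\log V_{k+1}-\frac1m\log V_k
\]
vanishes for them. By \eqref{var},
\[
E_{k+1}=\lambda E_k\quad\text{on }M_+,\qquad\lambda=\frac{V_{k+1}(\Omega)}{V_k(\Omega)}>0.
\]
Thus $\kappa\in\Gamma_{k+1}$ on $M_+$. The Newton inequalities give $E_j\ge\lambda E_{j-1}$, and hence $E_j\ge\lambda^j$, for $1\le j\le k$. So $M_+$ is also closed, and $M_+=M$.

By the definition of $\lambda$, we have $\int_M(E_k-\lambda E_{k-1})\gamma(\nu)\,d\mu=0$. The integrand is nonnegative, so $E_k^2=E_{k-1}E_{k+1}$ on $M$. The equality case of Newton's inequality gives $\kappa_1=\dots=\kappa_n=\lambda$. Then $d(\nu_W-\lambda X)=0$, and $M$ is a translate of $\lambda^{-1}\partial W$.
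\end{proof}

\section{Some Applications and Geometric Inequalities}

We record two consequences, for $W$ and $k$ as in Theorem \ref{t1}. The first extends the monotonicity of mixed volumes to non-convex domains.

\begin{corollary}
If $K\subset\Omega$ are star-shaped $k$-convex domains, then $V_j(K)\le V_j(\Omega)$ for $0\le j\le k$.
\end{corollary}

\begin{proof}
The case $j=0$ is trivial, so let $j\ge1$. Assume $u>0$ on $\partial\Omega$, and let $b>1$. For small $t>0$ we have $K+tW\subset b\Omega$. Apply Theorem \ref{t2} with $j$ in place of $k$, and let $b\to1$.
\end{proof}

The second is Minkowski's inequality with a third body.

\begin{corollary}
Let $\Omega$ be star-shaped and $k$-convex, and let $L$ be any convex body. Denote by $V_k(L)$ the mixed volume of $n+1-k$ copies of $L$ and $k$ copies of $W$. Then
\[
\int_ME_k(\kappa)\,h_L(\nu)\,d\mu\ge(n+1)\,V_k(\Omega)^{\frac{n-k}{n+1-k}}\,V_k(L)^{\frac1{n+1-k}}.
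\]
\end{corollary}

\begin{proof}
By \eqref{var} and the translation invariance of $V_k$, we have $\int_ME_k\,\nu\,d\mu=0$. So both sides are invariant under translations of $L$. They are also continuous in the Hausdorff metric. Hence the claim follows from \eqref{mink} by approximation of $L$.
\end{proof}

For example, let $W$ be the unit ball and $k=1$. Every star-shaped hypersurface $M$ with mean curvature $H\ge0$ then satisfies
\[
\int_MH\,h_L(\nu)\,d\mu\ge n\,|M|^{\frac{n-1}n}\,|\partial L|^{\frac1n}
\]
for every convex body $L$. When $L$ is a ball, this is the Minkowski inequality of \cite{GL}.

\end{document}
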